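# Geometric finiteness and hierarchical hyperbolicity of surface group extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dowdall, Durham, Leininger and Sisto conjectured that the surface group extension of every parabolically geometrically finite subgroup of a mapping class group is a hierarchically hyperbolic group. We show that the conjecture fails in every genus, and we determine exactly when its conclusion holds. The only obstruction is a linear relation among the twisting exponents of three boundary curves of a subsurface. We also characterize parabolic geometric finiteness by the geometry of the extension, extending the Farb–Mosher–Hamenstädt theorem to groups with parabolics.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least 2, and let $\Pi=\pi_1S$. The preimage in $\operatorname{Aut}(\Pi)$ of a subgroup $G\le \operatorname{Mod}(S)$ is an extension
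$$1\to\Pi\to\Gamma_G\to G\to1 .$$
Farb–Mosher [FM] and Hamenstädt [Ha] proved that $\Gamma_G$ is hyperbolic if and only if $G$ is convex cocompact. Mosher [Mo, Problem 6.2] asked for a corresponding theory of geometric finiteness.

A *twist group* is an infinite subgroup $H\le\operatorname{Mod}(S)$ with a finite-index abelian subgroup consisting of multitwists. Let $G$ be finitely generated, and let $\mathcal H$ be a finite family of twist subgroups. Following [DDLS2], $G$ is *parabolically geometrically finite* (PGF) relative to $\mathcal H$ if it is hyperbolic relative to $\mathcal H$ and an orbit map quasi-isometrically embeds its coned-off Cayley graph in the curve graph $\mathcal C(S)$.

**Conjecture** [DDLS2, Conjecture 1.11]. *If $G$ is PGF, then $\Gamma_G$ is a hierarchically hyperbolic group (HHG).*

### Previous results

Dowdall, Durham, Leininger and Sisto proved the conjecture for lattice Veech groups [DDLS1, DDLS2]. Bongiovanni extended this to finitely generated Veech groups [Bon].

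The strongest previous result is due to Dowdall, Durham, Leininger, Russell and Sisto [DDLRS]. They prove the conjecture when the peripheral subgroups are cyclic. For every PGF group, they also construct an action of $\Gamma_G$ on a hyperbolic tree bundle. They leave the higher rank case open, and they ask whether conditions on an HHG structure for $\Gamma_G$ can imply that $G$ is PGF. We settle both problems.

### New results

The multitwists in a twist group $H$ form a finite-index normal subgroup $H^0\cong\mathbb Z^r$. A *support* of $H$ is the multicurve on which some nontrivial element of $H^0$ twists. There is a largest support, $A_H$. For a curve $a\subset A_H$, let $n_a:H^0\to\mathbb Z$ be the exponent of the Dehn twist $D_a$.

**Definition.** Let $Y$ be a component of the complement of a support of $H$, and put
$$H_Y=\{h\in H^0: n_a(h)=0\text{ for every curve }a\text{ of }A_H\text{ contained in }Y\}.$$
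A *triangle* of $H$ consists of such a $Y$ and three curves $a,b,c$ in its frontier, such that the restrictions of $n_a,n_b,n_c$ to $H_Y$ are linearly dependent but pairwise linearly independent.

**Theorem A.** *Let $G$ be PGF relative to $\mathcal H$. The following are equivalent.*

1. *$\Gamma_G$ is an HHG.*
2. *Some finite-index subgroup of $\Gamma_G$ is an HHG.*
3. *No member of $\mathcal H$ has a triangle.*

**The conjecture is therefore false in every genus.** Take three distinct curves $a,b,c$ bounding a pair of pants, and let $H=\langle D_aD_c,D_bD_c\rangle$. Then $n_c=n_a+n_b$, so $H$ has a triangle. By Loa's theorem [Lo], $H$ and a sufficiently distant conjugate generate a PGF group $G\cong\mathbb Z^2*\mathbb Z^2$. No finite-index subgroup of $\Gamma_G$ is an HHG.

On the other hand, there is no triangle if $H$ is virtually generated by multitwists with no curves in common, for example by powers of Dehn twists. So the conjecture holds for these peripheral subgroups in every rank. The placement of the curves also matters. The group $\langle D_aD_c,D_bD_c\rangle$ has no triangle if $b$ separates $a$ from $c$.

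To state the second theorem, call the left cosets $P=gH$, with $H\in\mathcal H$, the *cusps*. The supports of $P$ are the $g$-translates of the supports of $H$, and $A_P=gA_H$. Consider the following condition.

**(Fill)** *Any two supports belonging to distinct cusps together fill $S$.*

For each support $B$ of each $H\in\mathcal H$, the stabilizer of $B$ in $\Gamma_H$ acts on the tree dual to the lifts of $B$. Call its vertex stabilizers *vertex subgroups*. They form finitely many conjugacy classes. Let $\hat\Gamma$ be the Cayley graph of $\Gamma_G$ coned off along the cosets of representatives of these classes. For Veech groups, this is the space studied in [DDLS1, Bon].

**Theorem B.** *Let $G\le\operatorname{Mod}(S)$ be finitely generated, and let $\mathcal H$ be a finite family of twist subgroups. Then $G$ is PGF relative to $\mathcal H$ if and only if (Fill) holds and $\hat\Gamma$ is hyperbolic.*

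For $\mathcal H=\emptyset$, this is the Farb–Mosher–Hamenstädt theorem. The "only if" direction is closely related to the tree bundle theorem of [DDLRS], and we prove the version we need. The "if" direction is new, and it does not assume that $G$ is relatively hyperbolic.

**Corollary C.** *Let $G\le \operatorname{Mod}(S)$ be finitely generated and hyperbolic relative to a family $\mathcal H$ of twist subgroups. Then $\Gamma_G$ has an HHG structure with maximal hyperbolic space equivariantly quasi-isometric to $\hat\Gamma$ if and only if $G$ is PGF relative to $\mathcal H$ and no member of $\mathcal H$ has a triangle.*

### Methods and credit

Sections 2–5 prove Theorem B. Ladders and tripods come from Mitra [Mi], Hamenstädt [Ha] and Mj–Sardar [MS]. As in [DDLRS], we use a form of flaring stated in the ambient metric.

Sections 6 and 7 construct the HHG structure. The use of quasimorphisms follows Hagen–Russell–Sisto–Spriano [HRSS], and we build them by integrating forms as in Barge–Ghys [BG]. The projections in Section 7 are modelled on those of [BHMS].

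Section 8 proves the obstruction. It is an equivariant relative of the branching-flat obstructions of Munro–Petyt [MP] and Bongiovanni–Ghosh–Gültepe–Hagen [BGGH]. It concerns HHG structures, and we make no claim about non-equivariant ones.

Throughout, $\Gamma=\Gamma_G$. The words "bounded" and "uniform" allow dependence on $G$, $\mathcal H$ and previously fixed choices. The letter $C$ denotes such a constant, which may change from line to line.

## 2. The setting

### The base

Fix a finite generating set of $G$ that contains generators of each $H\in\mathcal H$, with word metric $d_G$. Form $\hat G$ from the Cayley graph by adding a *$P$-edge* between any two elements of each cusp $P$. A geodesic of $\hat G$ contains at most one $P$-edge for each $P$.

Fix a complete clean marking $\mu$. For a subsurface $Y$, write $d_Y(g,g')=d_Y(g\mu,g'\mu)$ for the subsurface distance of [MM]. Write $d_a$ when $Y$ is the annulus about $a$.

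**Lemma 2.1.** *For an edge $\{g,g'\}$ of $\hat G$, we have $d_Y(g,g')\le C$ unless it is a $P$-edge and $Y$ is the annulus about a curve $a\subset A_P$. For a $P$-edge, we can write $g'=tgf$, where $t\in\operatorname{Stab}_G(P)$ is a multitwist and $f$ lies in a fixed finite set. Then $\big|d_a(g,g')-|n_a(t)|\big|\le C$.*

*Proof.* This is clear for generator edges. For $P=gH$, replace $\mu$ by a clean marking whose base contains $A_H$. This changes all projections by a bounded amount. Elements of $H^0$ change the new marking only by twisting the transversals of $A_H$. ∎

When $G$ is hyperbolic relative to $\mathcal H$, we use the following standard facts [Fa, Os].

- **(R1)** Each vertex on a side of a geodesic triangle in $\hat G$ is at bounded *$d_G$-distance* from a vertex on another side [Os, Theorem 3.26]. The same follows for quadrilaterals.
- **(R2)** Suppose $g,g'$ are equal, or are joined by an edge that is not a $P$-edge. Then any $\hat G$-nearest points of $P$ to $g$ and to $g'$ are at bounded $d_G$-distance.
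- **(R3)** Stabilizers of distinct cusps have finite intersection. Two infinite-order elements stabilizing distinct cusps generate a group containing a loxodromic isometry of $\hat G$.

By (R3), PGF implies (Fill). Indeed, two multitwists whose supports do not fill have a common fixed point in $\mathcal C(S)$.

### The fibres

Fix a hyperbolic structure $\Sigma$ on $S$, and let $F_g\cong\mathbb H^2$ be the universal cover of $g\Sigma$. All these *fibres* have the same circle at infinity $\partial=\partial\Pi$. The group $\Gamma$ acts freely on $\bigsqcup_g F_g$ by isometries between fibres, extending its action on $\partial$.

For a triple $\tau=(\xi,\eta,\zeta)$ of distinct points of $\partial$, let $s_\tau(g)\in F_g$ be the foot of the perpendicular from $\zeta$ to the geodesic $(\xi,\eta)$. We call $s_\tau$ a *section*. The Morse lemma gives:

**(2.1)** *If $d_G(g,g')$ is bounded, there is a uniform quasi-isometry $F_g\to F_{g'}$ extending the identity of $\partial$. It coarsely preserves sections and nearest-point projections to geodesics.*

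A *line* is a pair of points of $\partial$, realized as a geodesic in every fibre. Its two sides correspond to the two complementary arcs. It therefore makes sense to say that a line strictly separates points in different fibres. For a multicurve $B$, define:

- $d_B(x,y)$, the number of lifts of $B$ strictly separating $x$ from $y$;
- $\iota(\sigma,B)$, for a geodesic segment $\sigma$ in a fibre, the number of lifts of $B$ strictly separating the closed unit balls about the endpoints of $\sigma$.

The function $d_B$ satisfies the triangle inequality up to an additive error of 1. The function $\iota$ is superadditive under subdivision of $\sigma$.

Let $\mathcal B$ be the finite set consisting of one fixed curve $c_0$ and all supports of members of $\mathcal H$. Choose $\nu$ so that, for $B\in g\mathcal B$, at most $\nu$ lifts of $B$ meet any closed unit ball of $F_g$.

**Lemma 2.2.** *Let $B\in g\mathcal B\cap g'\mathcal B$.*

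1. *For every $\tau$, we have $d_B(s_\tau(g),s_\tau(g'))\le2\nu$.*
2. *If $z,z'$ are the projections of $x\in F_g$ and $x'\in F_{g'}$ to the same line, then $d_B(z,z')\le d_B(x,x')+2\nu$.*
3. *For all $\tau,\tau'$ and all $h\in G$, we have $\iota([s_\tau(h),s_{\tau'}(h)],B)\le d_B(s_\tau(g),s_{\tau'}(g'))+2\nu$.*

*Proof.* The projection $z$ of a finite or ideal point $x$ to $(\xi,\eta)$ is within distance 1 of all three sides of the triangle $\xi\eta x$. So if a line $e$ has distance greater than 1 from $z$, at least two of $\xi,\eta,x$ lie strictly on the same side of $e$ as $z$.

Thus a section lies on the same side of $e$ in all fibres where its distance from $e$ exceeds 1. This gives (1) and (3). Likewise, a line that separates $z$ from $z'$ and has distance greater than 1 from both must separate $x$ from $x'$. This gives (2). ∎

### The total space

Let $X$ be the graph with vertex set $\bigsqcup F_g$ and two kinds of edges. Join points at distance at most 1 in a fibre. Also join $s_\tau(g)$ to $s_\tau(g')$ whenever $d_G(g,g')=1$. By (2.1), $\Gamma$ acts metrically properly and coboundedly on $X$. Let $X_P$ be the subgraph over a cusp $P$.

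Form $\hat X$ by adding a *$P$-edge* between $x,y\in X_P$ whenever $d_B(x,y)\le2\nu$ for some support $B$ of $P$. Let $\hat X_P$ be $X_P$ together with its $P$-edges.

A vertex subgroup acts coboundedly on the set of points of $X_P$ that lie in the corresponding closed complementary region. These sets have diameter 1 in $\hat X$, and the endpoints of any $P$-edge are connected by a bounded chain of them. Hence $\hat X$ is equivariantly quasi-isometric to $\hat\Gamma$.

The projection $\hat X\to\hat G$ is 1-Lipschitz. By Lemma 2.2(1), every section is therefore an isometric embedding $\hat G\to\hat X$.

## 3. A crossing estimate

**Lemma 3.1.** *Assume (Fill). Let $g$ be a vertex of a geodesic $[g^-,g^+]$ in $\hat G$, and let $\sigma\subset F_g$ be a geodesic segment.*

*(a) Suppose $G$ is PGF. For every $\epsilon>0$ there are $N,K$ with the following property. If $g$ has distance at least $N$ from both $g^\pm$, and $B^\pm\in g^\pm\mathcal B$, then*
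$$|\sigma|\le\epsilon\big(\iota(\sigma,B^-)+\iota(\sigma,B^+)\big)+K .$$

*(b) Suppose $[g^-,g^+]$ is a shortest path between distinct cusps $P^-$ and $P^+$, and $B^\pm$ is a support of $P^\pm$. Then*
$$|\sigma|\le K\big(\iota(\sigma,B^-)+\iota(\sigma,B^+)+1\big).$$
*Here $K$ depends only on a bound for the length of the path. If $G$ is PGF, no such bound is needed.*

*Proof.* Suppose one of the statements fails. Take a sequence of configurations for which the required constants tend to infinity, and translate them so that $g=1$. We will find a subsequence, a length $L_0$ and integers $k_j\ge1$ such that every segment $\sigma\subset F_1$ of length $L_0$ satisfies
$$\iota(\sigma,B_j^-)+\iota(\sigma,B_j^+)\ge k_j .\tag{3.1}$$
In case (a) we will also have $k_j\to\infty$. Superadditivity then gives the contradiction.

Each vertex meets finitely many generator edges and finitely many cusps. After passing to a subsequence, the paths $[1,g_j^+]$ therefore behave in one of three ways. In each case we define a geodesic lamination $\lambda^+$ on $\Sigma$.

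*(i) The paths are constant.* This happens only in (b). We may assume that $P_j^+=Q^+$ and $B_j^+$ are constant. Put $\lambda^+=B_j^+$.

*(ii) The paths have a constant initial part, followed by $Q^+$-edges with distinct endpoints $h_j$, for a fixed cusp $Q^+$.* Let $t_j$ be the multitwists given by Lemma 2.1. We may assume they are distinct, and that each sequence $n_a(t_j)$ is constant or diverges. Let $\lambda^+$ be the support of $t_2t_1^{-1}$. It is a support of $Q^+$, and $d_a(1,h_j)\to\infty$ for every $a\subset\lambda^+$.

The remaining path $[h_j,g_j^+]$ has no $Q^+$-edge. By (Fill), $a$ belongs to no support of another cusp. If the path has bounded length, Lemma 2.1 therefore bounds $d_a(h_j,g_j^+)$. If $G$ is PGF, Lemma 2.1 handles a bounded initial part. The rest maps to a quasigeodesic of $\mathcal C(S)$ far from $a$, and the bounded geodesic image theorem [MM, Theorem 3.1] again gives a bound.

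For large $j$, the multicurve $B_j^+$ crosses $a$. In (a), this is because it is far from $a$ in $\mathcal C(S)$. In (b) it follows from (Fill), since a shortest path to $P_j^+$ has no $P_j^+$-edge. Thus $d_a(\mu,B_j^+)\to\infty$, and $B_j^+$ crosses $a$ at angles tending to zero. So lifts of $B_j^+$ converge to each lift of $a$. Their translates along that lift by any fixed number of periods converge to it as well.

*(iii) The paths converge to a geodesic ray.* Here $G$ is PGF, so the ray determines a point of $\partial\mathcal C(S)$, and $B_j^+$ converges to that point. By Klarreich's theorem [Kl], this point is a minimal filling lamination $\lambda^+$, which is contained in every Hausdorff limit of $B_j^+$.

In all cases, each neighbourhood of a lifted leaf of $\lambda^+$ eventually contains a lift of $B_j^+$. In (ii) and (iii), the number of such lifts tends to infinity. For (iii), this holds because $\lambda^+$ has no isolated leaves.

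Define $\lambda^-$ in the same way. We claim that every complete geodesic of $\Sigma$ crosses $\lambda^-$ or $\lambda^+$ transversely.

If both are multicurves, their cusps $Q^\pm$ are distinct. This is because a geodesic has at most one edge in any cusp, and the path in (b) has no $P^\pm$-edge. So (Fill) proves the claim. Otherwise, say $\lambda^+$ is minimal and filling. It differs from $\lambda^-$, because a bi-infinite quasigeodesic has distinct endpoints. Hence it crosses $\lambda^-$. A geodesic that does not cross $\lambda^+$ is asymptotic to one of its leaves. It therefore accumulates on all of $\lambda^+$, and so crosses $\lambda^-$.

It follows that a long enough segment centred at any given unit tangent vector has its end balls separated by a lifted leaf. This is an open condition on the vector and the leaf. Compactness of the unit tangent bundle of $\Sigma$ now gives (3.1). ∎

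## 4. PGF implies hyperbolicity

We use three criteria, each with uniform control of constants.

- **(G1)** A connected graph is hyperbolic if its pairs of vertices can be joined by paths that form uniformly slim triangles and have bounded diameter for adjacent pairs [Bow, Proposition 3.1].
- **(G2)** The union of two hyperbolic graphs along a subgraph isometrically embedded in both is hyperbolic. This is the one-edge case of the Bestvina–Feighn combination theorem; see [KS].
- **(G3)** A finite line of uniformly hyperbolic graphs is hyperbolic if its edge spaces are uniformly quasi-isometrically embedded in the total space, and the two edge spaces in each vertex space have bounded projections to each other [MS, Corollary 1.52].

### Ladders

Fix a line $\ell=(\xi,\eta)$ and a component $J$ of $\partial\setminus\{\xi,\eta\}$. For $t\in J$, write $(g,t)$ for $s_{(\xi,\eta,t)}(g)$. A compact interval $I\subset J$ determines a segment $I_g\subset F_g$, whose length we denote by $m_g(I)$.

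Call $I$ *short at $g$* if $m_g(I)\le1$, or if no lift of some support of a cusp containing $g$ strictly separates the endpoints of $I_g$. Subintervals of short intervals are short.

The *ladder* $L$ has vertex set $G\times J$. It has a copy of $\hat G$ at each level $t$, and an edge from $(g,s)$ to $(g,t)$ whenever $[s,t]$ is short at $g$. For an interval $I$, let $L_I$ be the subgraph on $G\times I$. Moving levels to the nearest point of $I$ is a 1-Lipschitz retraction, so $L_I$ is isometrically embedded.

We record two facts. The first is immediate, and the second follows from Lemma 2.2(3).

**(4.1)** *If $d_L((g,s),(g,t))\le R$, then $[s,t]$ is covered by at most $R$ intervals, each short at a vertex within distance $R$ of $g$.*

**(4.2)** *If $I$ is short at $b$, some $B\in b\mathcal B$ satisfies $\iota(I_h,B)\le3\nu$ for all $h$. If $\mathcal H\neq\emptyset$, we may take $B$ to be a support of a cusp containing $b$.*

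The next lemma needs no hypothesis on $G$.

**Lemma 4.1.** *The inclusion $L\to\hat X$ is a uniform quasi-isometric embedding.*

*Proof.* The inclusion is 1-Lipschitz. We show that fibrewise projection to $\ell$ is a coarsely Lipschitz retraction. Edges of $X$ are handled by (2.1). Suppose a $P$-edge with support $B$ has endpoints projecting to $(g,t)$ and $(g',t')$. Lemma 2.2 bounds $d_B((g,t),(g,t'))$. So $[t,t']$ is a union of boundedly many intervals short at $g$. ∎

For the rest of this section, assume $G$ is PGF. Say that $g$ is *$N$-deep* in a geodesic if it is a vertex at distance at least $N$ from both ends.

Apply Lemma 3.1(a) with $B^\pm=g^\pm c_0$. Since $\iota(I_g,B^\pm)\le\nu(m_{g^\pm}(I)+3)$, we obtain $N,K$ such that
$$m_g(I)\le\tfrac14\max\{m_{g^-}(I),m_{g^+}(I)\}+K\quad\text{whenever $g$ is $N$-deep in }[g^-,g^+].\tag{F}$$

**Lemma 4.2.** *There are an integer $K_0$ and a function $N(R)$ with the following property. If $d_L((g^\pm,s),(g^\pm,t))\le R$ for both signs, then $m_g([s,t])\le K_0$ for every $N(R)$-deep vertex $g$ of $[g^-,g^+]$.*

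*Proof.* By (4.1), $[s,t]$ is covered by at most $R^2$ intervals $I$, each short at two vertices $b^\pm$ within distance $R$ of $g^\pm$. If $g$ is deep enough, (R1) places it at bounded $d_G$-distance from a deep vertex of $[b^-,b^+]$. Then (4.2), Lemma 3.1(a) and (2.1) bound $m_g(I)$.

So $m_g([s,t])$ is bounded in terms of $R$ at all sufficiently deep vertices. Each application of (F) increases the required depth by $N$ and replaces a bound $u$ by $u/4+K$. After a number of applications depending only on $R$, the bound is at most $2K$. ∎

**Lemma 4.3.** *Ladders are uniformly hyperbolic.*

*Proof.* Call a compact interval $I$ a *block* if $m_o(I)\le K_0$ for some $o\in G$. We first treat $L_I$ for a block $I$.

For $x=(a,s)\in L_I$, let $\gamma_x:[0,|x|]\to L_I$ be the lift to level $s$ of a geodesic from $o$ to $a$. Suppose $d(\gamma_x(k),\gamma_y(k))\le R$. By Lemma 4.2 and hyperbolicity of $\hat G$, the two paths are $\kappa_1$-close on $[N'(R),k-N'(R)]$, for a uniform constant $\kappa_1$ and some function $N'$. If $k\ge2N'(R)$, apply this again at time $k-N'(R)$, with $R=\kappa_1$. We obtain a uniform $\kappa\ge K_0$ such that the paths are $\kappa$-close on all of $[0,k-2N'(R)]$.

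Let $\langle x,y\rangle$ be the largest integer $k\le\min(|x|,|y|)$ such that $\gamma_x$ and $\gamma_y$ are $\kappa$-close on $[0,k]$. The previous paragraph gives
$$\langle x,z\rangle\ge\min\{\langle x,y\rangle,\langle y,z\rangle\}-C.$$
It also gives $\langle x,y\rangle\ge|x|-C$ for adjacent $x,y$. Join $x$ to $y$ by descending $\gamma_x$ to time $\langle x,y\rangle$, crossing to $\gamma_y$, and ascending. The two inequalities show that these paths satisfy (G1).

Now subdivide an arbitrary compact interval $I$ into the least possible number of blocks. Group consecutive blocks in pairs, possibly leaving one at the end. By (G2), the ladder of each pair is uniformly hyperbolic.

By minimality, a pair is not a block. So by Lemma 4.2, the vertices over which its two boundary levels are $R$-close form a set of diameter at most $2N(R)$. These levels therefore have bounded projections to each other.

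Finally, a short interval meets only boundedly many pairs, up to a harmless modification of the subdivision. To make this precise, enlarge the class of blocks to all intervals that are unions of at most $K_0$ intervals short at a single vertex $o$. The argument for one block is unchanged, since it used only that $\{o\}\times I$ has diameter at most $K_0$. For a minimal subdivision into these blocks, a pair still has $m_g>K_0$ for every $g$, and now no short interval contains a pair. Hence $L_I$ is uniformly quasi-isometric to the line of spaces formed by the pairs, and (G3) applies.

The isometrically embedded graphs $L_I$ exhaust $L$, so $L$ is uniformly hyperbolic. ∎

**Proposition 4.4.** *If $G$ is PGF, then $\hat X$ is hyperbolic.*

*Proof.* Consider an ideal triangle $\xi\eta\zeta$. Cut the ladder of each side along the section given by the opposite vertex. These three sections are uniformly close in every fibre. Take one half-ladder towards each ideal vertex, and glue the three along their boundary copies of $\hat G$. By (G2), the resulting *tripod* is uniformly hyperbolic.

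The tripod maps to $\hat X$ coarsely Lipschitzly. Any two of its legs are fibrewise close to the two halves of a ladder, and a path between those halves crosses the central section. So Lemma 4.1 shows that the map is a uniform quasi-isometric embedding. Consequently:

**(4.3)** *Triangles of uniform quasigeodesics that stay near the three ladders of an ideal triangle are uniformly slim.*

Say that $x$ *$\theta$-sees* a line if the endpoints of the line subtend an angle of at least $\theta$ at $x$, in the fibre of $x$. This bounds the distance from $x$ to the line. If $x$ and $y$ both $\pi/12$-see $\ell$, let $\gamma_\ell(x,y)$ be a uniform quasigeodesic joining them near a ladder of $\ell$.

*Any two points $x,y$ both $\pi/3$-see some line.* Take three ideal points equally spaced as seen from $x$, and two that are antipodal as seen from $y$. One of the three makes an angle of at least $\pi/3$ at $x$ with both of the two. It makes an angle of at least $\pi/2$ at $y$ with one of them.

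*If $x,y$ both $\pi/6$-see $\ell$ and $\ell'$, then $\gamma_\ell(x,y)$ and $\gamma_{\ell'}(x,y)$ are uniformly close.* Choose $\zeta$ making an angle of at least $\pi/4$ at $x$ with all four endpoints. At $y$, it makes an angle of at least $\pi/12$ with some endpoint $\eta$ of $\ell$ and some endpoint $\eta'$ of $\ell'$. Consecutive lines in the list $\ell,(\zeta,\eta),(\zeta,\eta'),\ell'$ share an endpoint, so (4.3) applies to them.

Now take three points $x,y,z$. Choose a line $(\xi,\eta)$ that is $\pi/3$-seen by $x$ and $y$. Choose $\zeta\neq\eta$ so that $z$ $\pi/3$-sees $(\xi,\zeta)$. Each of the three points $\pi/6$-sees two sides of $\xi\eta\zeta$, so each pair $\pi/6$-sees a common side. By (4.3), our paths form slim triangles. They are uniform quasigeodesics, so (G1) applies. ∎

## 5. Hyperbolicity implies PGF

Assume that (Fill) holds and that $\hat X$ is hyperbolic. We prove that $G$ is PGF.

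**Step 1: relative hyperbolicity.** Sections embed $\hat G$ isometrically, so $\hat G$ is hyperbolic. Consider a path of length $n$ from $1$ to $h\in H$ that uses no edge of the cusp $H$. By Lemma 2.1 and (Fill), $d_a(1,h)\le Cn+C$ for all $a\subset A_H$. Only finitely many $h\in H$ satisfy this. Thus $\mathcal H$ is hyperbolically embedded with respect to a finite set. By [DGO, Proposition 4.28], $G$ is hyperbolic relative to $\mathcal H$.

**Step 2: flaring.** We prove (F). Suppose $m_{g^\pm}(I)\le R$. The sections at the two ends of $I$ lift $[g^-,g^+]$ to geodesics of $\hat X$. Over vertices that are deep enough in terms of $R$, these geodesics are within a distance independent of $R$. By Lemma 4.1, the same is true in the ladder.

Let $g$ be sufficiently deep, and let $g_1,g_2$ lie at a fixed distance $r_0$ on either side of it. By (4.1), $I$ is covered by boundedly many intervals $I'$, each short at two vertices $b_1,b_2$ within bounded distance of $g_1,g_2$.

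If $\mathcal H=\emptyset$, then (2.1) bounds $m_g(I')$. Otherwise, (4.2) provides supports of cusps $P_i\ni b_i$. Choose $r_0$ large, independently of $R$. Then $P_1\neq P_2$, and by (R1) a shortest path between them passes within bounded $d_G$-distance of $g$. This path has bounded length, so Lemma 3.1(b) bounds $m_g(I')$.

Thus $m_g(I)\le K$ at deep vertices, with $K$ independent of $R$. Take $R=8K$. An arbitrary interval $I$ can be cut into at most $(m_{g^-}(I)+m_{g^+}(I))/R+1$ intervals with both $m_{g^\pm}\le R$. Summing gives (F).

**Step 3: lengths of curves.** Let $g_0,\dots,g_n$ be a geodesic of $\hat G$. Write $l_k(c)$ for the length of a closed geodesic $c$ in $g_k\Sigma$. Apply (F) to many periods of the axis of $c$, and divide by the number of periods. This gives (F) for $l_k(c)$ with no additive constant. Iterating, and using the positive systole of $\Sigma$, we find $\epsilon_1>0$ with
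$$\max\{l_i(c),l_j(c)\}\ge\epsilon_1e^{\epsilon_1|j-i|}.\tag{5.1}$$

This has two consequences. First, any curve has bounded length for only boundedly many indices. Second, taking $c=g_ic_0$ shows that the word length of $g_i^{-1}g_j$ in $\operatorname{Mod}(S)$ is at least $|j-i|/C-C$.

**Step 4: subsurface projections.** We claim that, for every proper subsurface $Y$ and all $i<j$, all but boundedly many $k\in[i,j]$ satisfy
$$\min\{d_Y(g_k,g_i),d_Y(g_k,g_j)\}\le C.\tag{5.2}$$
By Step 3, we may assume that $g_k$ is $N$-deep in $[g_i,g_j]$ and that $\partial Y$ is very long in $g_k\Sigma$.

If two disjoint lines have distance $d$ in a fibre, the projection of one to the other has length $m$, where $\sinh(m/2)\sinh d=1$. This length equals $m_g(I)$ for an interval $I$ that does not depend on $g$. So (F) gives $\epsilon_0\in(0,1)$ with the following property:

*Two disjoint lines within distance $\epsilon_0$ in $F_{g_k}$ are within distance 1 in $F_{g_i}$ or in $F_{g_j}$.*

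Suppose $Y$ is not an annulus. Its area is bounded and its boundary is long, so its shortest essential arc has length at most $\epsilon_0$ in $g_k\Sigma$. The same arc class has length at most 1 in $g_i\Sigma$ or $g_j\Sigma$. An arc of bounded length in $g\Sigma$ has bounded intersection with $g\mu$. This proves (5.2).

Suppose $Y$ is the annulus about $c$. Since $c$ is long, three of its lifts meet a ball of radius $\epsilon_0/2$ in $F_{g_k}$. This radius is less than the inradius of an ideal triangle, so one lift $\tilde c$ separates the other two, $\ell$ and $\ell'$. Let $\beta$ be a line from an endpoint of $\ell$ to an endpoint of $\ell'$.

Consider any fibre $F_g$ in which $d(\ell,\ell')\le1$. Since $c$ is simple, each of $\ell,\ell'$ projects to at most one period of $\tilde c$. The two projections are within distance 1. So the projection of $\beta$ covers boundedly many periods of $\tilde c$. The same holds for the lifts crossing $\tilde c$ of the bounded-length curves of $g\mu$. Hence $\beta$ is boundedly close to $g\mu$ in the annular curve graph of $c$. This applies to $g=g_k$ and to one of $g_i,g_j$, proving (5.2).

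Call an edge *exceptional for $Y$* if it is the exception in Lemma 2.1. If no edge between $g_i$ and $g_j$ is exceptional, consecutive projections to $Y$ are boundedly close. Then (5.2) gives a uniform bound
$$d_Y(g_i,g_j)\le C_0.\tag{5.3}$$
A non-annular subsurface has no exceptional edge. By (Fill), an annulus has at most one on our geodesic.

**Step 5: progress in the curve graph.** Let $M_0$ exceed the constants in the bounded geodesic image theorem and the large link lemma of [MM]. Call an edge of the geodesic *big* if its endpoints have distance greater than $2C_0+M_0$ in some annulus. By (5.3), that annulus satisfies $d_a(g_i,g_j)>M_0$ whenever the edge lies between $g_i$ and $g_j$. Distinct big edges give distinct annuli.

Let $q$ be the number of big edges, and let $D=d_S(g_0,g_n)$. All proper non-annular projections are bounded. Applying the large link lemma inductively on complexity therefore gives $q\le C(D+1)$.

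Deleting the big edges leaves $q+1$ subpaths. Let $n_s$ be their lengths, and let $D_s$ be the distances between their endpoints in $\mathcal C(S)$. Applying the bounded geodesic image theorem at each big edge in turn gives $\sum D_s\le D+Cq$.

On each subpath, all proper projections are bounded. The Masur–Minsky distance formula and Step 3 then give $n_s\le C(D_s+1)$. Therefore
$$n=q+\sum n_s\le C(D+1).$$
The orbit map is coarsely Lipschitz by Lemma 2.1, so it is a quasi-isometric embedding. Together with Proposition 4.4, this proves Theorem B. ∎

## 6. Twist groups without triangles

### The axioms

A *hierarchy* on a space $X$ consists of a constant $E$ and a set of *domains*. Each domain $U$ has:

- an $E$-hyperbolic graph $\mathcal CU$;
- a uniformly coarsely Lipschitz and coarsely surjective map $\pi_U:X\to\mathcal CU$;
- a nonempty set $\mathcal R_U\subset X$.

Write $d_U$ for the distance after projecting to $\mathcal CU$, and put $\rho^U_V=\pi_V(\mathcal R_U)$. We require the following.

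- **(H1)** There is a partial order $\sqsubseteq$, called nesting, with a greatest element and chains of bounded length. There is a symmetric relation $\perp$ between incomparable domains, such that $U\sqsubseteq V\perp W$ implies $U\perp W$. For $U\sqsubseteq W$, the domains nested in $W$ and orthogonal to $U$, if there are any, are all nested in one domain $W'\sqsubsetneq W$. Pairs that are neither nested nor orthogonal are *transverse*, written $\pitchfork$.
- **(H2)** If $U\sqsubsetneq V$ or $U\pitchfork V$, then $\operatorname{diam}\rho^U_V\le E$. If $U\sqsubseteq V$, then $\mathcal R_U\cap\mathcal R_V\ne\emptyset$.
- **(H3)** If $U\pitchfork V$, then $\min\{d_U(x,\mathcal R_V),d_V(x,\mathcal R_U)\}\le E$ for all $x$.
- **(H4)** If $U\sqsubsetneq W$ and $d_U(x,y)>E$, every geodesic from $\pi_W(x)$ to $\pi_W(y)$ passes within distance $E$ of $\rho^U_W$.
- **(H5)** Given $W,x,y$, there are at most $Ed_W(x,y)+E$ proper subdomains of $W$ such that every $U\sqsubsetneq W$ with $d_U(x,y)>E$ is nested in one of them.
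- **(H6)** Given pairwise orthogonal $U_i$ and points $p_i\in\mathcal CU_i$, some $x\in\bigcap\mathcal R_{U_i}$ satisfies $d(\pi_{U_i}(x),p_i)\le E$ for all $i$.
- **(H7)** A common bound on all $d_U(x,y)$ gives a bound on $d(x,y)$.

These conditions imply the axioms of a hierarchically hyperbolic space [BHS2, Definition 1.1 and Proposition 1.11]. A group is an HHG if it acts metrically properly and coboundedly on such a space, with all the data equivariant and with finitely many orbits of domains.

**Remark 6.1.** Suppose $\mathcal CW$ has vertex set $X$, the map $\pi_W$ is the identity, and (H4) holds. Then it suffices to check (H5) for edges of $\mathcal CW$. Indeed, by (H4), only a bounded part of a geodesic contributes more than a bounded amount to $d_U$. So a large value of $d_U(x,y)$ forces a large value on a single edge.

**Proposition 6.2.** *If a twist group $H$ has no triangle, then $X_H$ has a $\Gamma_H$-equivariant hierarchy with finitely many orbits of domains. Its maximal space is $\hat X_H$, with the identity as projection.*

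The proof occupies the rest of this section.

### Regions and bases

Let $T$ be the tree dual to the lifts of $A=A_H$. Let $\mathbb V=H^0\otimes\mathbb R\subset\mathbb R^A$, of dimension $r$. Each edge $e$ of $T$ gives a nonzero functional $n_e$ on $\mathbb V$. For a subtree $W$, put
$$\mathbb V_W=\bigcap_{e\subset W}\ker n_e .$$

A *boundary edge* of $W$ is an edge with exactly one endpoint in $W$. Call $W$ a *region* if $n_e|_{\mathbb V_W}\neq0$ for every boundary edge $e$.

The regions other than $T$ are exactly the components obtained by deleting the edges lying over a support of $H$. Single vertices are regions, and so are nonempty intersections of regions. Each vertex lies in boundedly many regions. For a region $W$ with boundary edge $e$, the smallest region $W+e$ containing both satisfies $\mathbb V_{W+e}=\mathbb V_W\cap\ker n_e$.

In this language, a triangle is a region $W$ with three boundary edges whose functionals on $\mathbb V_W$ are dependent but pairwise independent.

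Call a region $v\ne T$ *simple* if all its boundary functionals are proportional on $\mathbb V_v$. Let $t_v\in\mathbb V_v$ be a unit vector orthogonal to their common kernel. It is canonical up to sign.

The next lemma is the only place where we use the absence of triangles.

**Lemma 6.3.** *Let $W$ be a region. For each boundary edge $e$, exactly one simple region contains $W$ but not $e$. The vectors $t_v$, for the simple regions $v\supset W$, form a basis of $\mathbb V_W$.*

*Proof.* Induct on $\dim\mathbb V_W$. The case $W=T$ is trivial. If $W$ is simple, every larger region contains all its boundary edges, so $W$ itself is the required region.

Otherwise, consider the boundary edges $f$ whose functionals on $\mathbb V_W$ are not proportional to $n_e$. For each of them, $e$ is a boundary edge of $W+f$. Induction gives a unique simple region $v_f\supset W+f$ not containing $e$. Every simple region containing $W$ but not $e$ is one of these.

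It remains to see that $v_f=v_{f'}$. If $n_f$ and $n_{f'}$ are proportional on $\mathbb V_W$, then $W+f=W+f'$. If not, then $n_e,n_f,n_{f'}$ are independent on $\mathbb V_W$, since there is no triangle. So $e$ is a boundary edge of $W+f+f'$. The simple region that induction provides for this region equals both $v_f$ and $v_{f'}$.

Finally, the simple regions containing $W$ are those containing $W+e$, together with one further region $v$. This region satisfies $n_e(t_v)\neq0$, so the statement about bases follows by induction. ∎

### A geometric model

The finite group $H/H^0$ acts on the Teichmüller space of $S$ cut along $A$, with all boundary lengths equal to 1. This action has a fixed point. To see this, apply Nielsen realization [Ke] to the stabilizer of each component, and give the quotient orbifolds metrics with the appropriate boundary lengths.

The ways of regluing this fixed structure form an affine space over $\mathbb R^A$. The group $H$ acts on it affinely, and $H^0$ acts by translations. The finite group $H/H^0$ fixes a point of the quotient by $\mathbb V$. So there is an $H$-invariant affine subspace $\mathbb A$ parallel to $\mathbb V$.

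Let $M\to\mathbb A$ be the bundle of universal covers of these hyperbolic surfaces. It is a union of *pieces*
$$M_w=\Delta_w\times\mathbb A,$$
indexed by the vertices $w$ of $T$. Here $\Delta_w\subset\mathbb H^2$ is convex with geodesic boundary. Adjacent pieces meet in a *wall* $M_e\cong\mathbb R^{r+1}$. The two product structures on a wall differ by a shear along the line $e$, with linear part $\pm n_e$.

With the piecewise product metric, $\Gamma_H$ acts properly and cocompactly on $M$. For a region $W$, put $M_W=\bigcup_{w\in W}M_w$. By the Helly property for trees, a finite family of pairwise intersecting sets $M_W$ contains a common wall.

### Twist coordinates

By Lemma 6.3, the vectors $t_v$ with $v\ni w$ form a basis of $\mathbb V$. Let $\alpha_{v,w}$ be the dual basis of constant 1-forms on $\mathbb A$.

Exactly $r+1$ simple regions $v$ satisfy $M_v\supset M_e$. Of these, $r-1$ contain $e$, and there is one more on each side. For each of them, lift $t_v$ to a vector tangent to $M_e$, using the product structure of an adjacent piece belonging to $v$. If both pieces belong to $v$, the two lifts agree, since $n_e(t_v)=0$.

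These $r+1$ vectors form a basis. Indeed, those coming from one side span the $\mathbb A$-direction of that side, and the remaining one is sheared out of it. Let $\omega_{v,e}$ be the dual basis. Set $\alpha_{v,w}=0$ and $\omega_{v,e}=0$ in all other cases.

On a wall $M_e\subset M_w$, we have
$$\omega_{v,e}=\alpha_{v,w}+c_{v,e,w}\,ds_e,$$
where $s_e$ is arclength along the boundary line $e$ of $\Delta_w$. The coefficients take finitely many values. Moreover:

**(6.1)** *If $v$ contains the other endpoint of $e$ but not $w$, then $\alpha_{v,w}=0$ and $c_{v,e,w}\ne0$.*

Choose disjoint closed collars of a fixed width about all boundary lines. Extend $s_e$ to its collar by nearest-point projection. Let $\chi_e\ge0$ be a fixed smooth function of the distance to $e$, supported in the collar and equal to 1 on its inner half. Define
$$\Omega_v|_{M_w}=\alpha_{v,w}+\sum_e c_{v,e,w}\,\chi_e\,ds_e .$$
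These forms agree on walls, and $\Gamma_H$ permutes them up to sign. The form $\Omega_v$ is supported in $M_v$ together with the collars of its boundary walls.

For definiteness, regard a point of a wall as two points, one in each adjacent piece. A *special path* from $x$ to $y$ passes through the pieces along the geodesic of $T$. In each piece, it projects to the shortest segment of $\Delta_w$ from the entry line (or from $x$) to the exit line (or to $y$). Between these segments it moves within walls.

Let $\phi_v(x,y)$ be the integral of $\Omega_v$ along a special path. This does not depend on the choice of path, because $\Omega_v$ is closed on each wall and on each product of a segment with $\mathbb A$.

We claim that
$$|\phi_v(x,y)+\phi_v(y,z)+\phi_v(z,x)|\le C .$$
Choose the three paths to coincide in pairs outside the median piece $M_w$. What remains projects to a geodesic polygon in $\Delta_w$ with at most six sides. The form $d\Omega_v$ is a bounded multiple of the area form of $\Delta_w$, so Stokes' theorem gives the claim.

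Let $\mathcal C[v]$ be the graph on $M$ in which $x,y$ are adjacent when $|\phi_v(x,y)|$ is at most a large fixed constant. The function $\phi_v(x_0,\cdot)$ is a uniform quasi-isometry from this graph to $\mathbb R$.

### Basic domains

There are two kinds of *basic domain*. For both, the projection is the identity on $M$, and it is coarsely Lipschitz.

**Twists.** Each simple region $v$ gives a domain $[v]$, with the space $\mathcal C[v]$ above and $\mathcal R_{[v]}=M_v$.

**Regions.** Each region $W$ is a domain, with $\mathcal R_W=M_W$. The graph $\mathcal CW$ has vertex set $M$. Two points are adjacent if one of the following holds:

1. they are at distance at most 1;
2. they lie in $M_{W'}$ for a region $W'\subsetneq W$;
3. they lie in the closed half-space beyond the same boundary wall of $M_W$.

If $W=\{w\}$, this graph is quasi-isometric to $\Delta_w$ with its boundary lines coned off. Otherwise, it is quasi-isometric to the tree $W$ with its proper subregions coned off.

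Coning off uniformly quasiconvex subsets preserves hyperbolicity, and it takes geodesics Hausdorff-close to geodesics [KR]. So $\mathcal CW$ is uniformly hyperbolic, and special paths are uniformly Hausdorff-close to its geodesics.

The relations are as follows.

- Regions are nested by inclusion, and are otherwise transverse.
- Distinct twists $[u],[v]$ are orthogonal if $M_u\cap M_v\ne\emptyset$, and are otherwise transverse.
- We set $[v]\perp W$ if $W\subset v$, and $[v]\pitchfork W$ if $M_v\cap M_W=\emptyset$. In all other cases, $[v]\sqsubsetneq W$.

These definitions make nesting transitive, with greatest element $T$, and orthogonality passes to subdomains. Non-transverse basic domains have intersecting sets $\mathcal R$. Each wall lies in boundedly many $\mathcal R_U$.

Let $\mathcal N_U$ be $\mathcal R_U$ together with the collars of its boundary walls. The definitions give:

**(6.2)** *If a special path from $x$ to $y$ misses $\mathcal N_U$, then $d_U(x,y)\le1$.*

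### Verification for basic domains

**(H2).** If $\mathcal R_U\cap\mathcal R_V=\emptyset$, use (6.2). In the remaining cases $V$ is a region, and the region underlying $U$ meets it in a proper subregion or not at all. Then $\mathcal R_U$ has diameter at most 3 in $\mathcal CV$.

**(H3).** Suppose first that $\mathcal R_U\cap\mathcal R_V=\emptyset$. Choose a piece $M_w$ between them, with walls $M_e$ and $M_f$ facing $\mathcal R_U$ and $\mathcal R_V$ respectively. Follow a special path from $x$ until it first meets $M_w$. By symmetry, assume that its $\Delta_w$-coordinate there is at least as close to $e$ as to $f$.

The perpendicular to $e$ then misses the collar of $f$. So we can reach $\mathcal R_U$ by three special paths that miss $\mathcal N_V$, and (6.2) applies.

If $\mathcal R_U\cap\mathcal R_V\neq\emptyset$, both domains are regions. If they are disjoint subtrees, they share a boundary edge, and $x$ lies beyond its wall for one of them. If they intersect, either $x\in M_{U\cap V}$, or $x$ lies beyond a boundary wall of $M_{U\cap V}$. That wall lies in both $M_U$ and $M_V$, and it bounds one of them. Each case gives (H3).

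**(H4).** This follows from (6.2), since special paths are close to geodesics in $\mathcal CW$.

**(H5).** Use Remark 6.1. Edges of type 1 have bounded projections. For an edge of type 2 in $M_{W'}$, (H2) shows that a domain with large projection is nested in $W'$ or orthogonal to it. At most $r$ basic domains are orthogonal to $W'$. For an edge of type 3 beyond $M_e$, (6.2) shows that any $U\sqsubsetneq W$ with large projection has $\mathcal R_U\supset M_e$. There are boundedly many such $U$.

**(H6).** An orthogonal family contains at most one region $W$. If it contains one, choose a wall of $M_W$ close to the prescribed point of $\mathcal CW$. Otherwise, choose a common wall by the Helly property. This wall $M_e$ lies in every relevant $\mathcal R_U$. The forms $\omega_{v,e}$ are independent, so we can prescribe all the twist coordinates within it.

**(H7).** Suppose all $d_U(x,y)$ are bounded. Let $w_0,\dots,w_n$ be the geodesic of $T$ from $x$ to $y$, with edges $e_1,\dots,e_n$. For a region $W$ containing an edge, the part of this geodesic in $W$ is covered by boundedly many edges and proper subregions. Induction up the inclusion order therefore bounds $n$.

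Let $\sigma_i\subset\Delta_{w_i}$ be the segments of a special path. Their endpoints are at bounded distance after the boundary lines are coned off. They meet their entry and exit lines orthogonally.

For any other boundary line $f$ of $\Delta_{w_i}$, take the simple region $v$ containing the far endpoint of $f$ but not $w_i$. By (6.1),
$$\phi_v(x,y)=c_{v,f,w_i}\int_{\sigma_i}\chi_f\,ds_f,\qquad c_{v,f,w_i}\ne0 .$$
So $\sigma_i$ spends bounded time in every collar. Bounded coset penetration [Fa] now bounds its length.

Choose the special path to have constant $\mathbb A$-coordinate, except for a final displacement in $M_{w_n}$. Let $\delta_i$ be its displacement along the line $e_i$. Let $v_i$ be the simple region containing $w_{i-1}$ but not $w_i$.

Up to bounded error, $\phi_{v_i}(x,y)$ is a linear combination of $\delta_1,\dots,\delta_i$. By (6.1), the coefficient of $\delta_i$ is nonzero. Induction on $i$ bounds every $\delta_i$. Finally, the coordinates $\phi_v$ with $v\ni w_n$ bound the last displacement, because the forms $\alpha_{v,w_n}$ are a basis. So $d(x,y)$ is bounded.

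### Completing the set of domains

To obtain the last clause of (H1), add a *composite domain* $\mathbf U$ for each set of at least two pairwise orthogonal basic domains. Let $\mathcal C\mathbf U$ be a point, and put $\mathcal R_{\mathbf U}=\bigcap_{U\in\mathbf U}\mathcal R_U$. Identify basic domains with singletons. Put $\mathbf U\sqsubseteq\mathbf V$ if each member of $\mathbf U$ is nested in a member of $\mathbf V$. Define orthogonality member by member.

The members occurring in any chain are pairwise non-transverse, so they share a wall. This gives bounded chain length, finitely many orbits, and the second part of (H2).

If $\mathbf U$ is transverse to or properly nested in a basic domain, one of its members is transverse to or properly nested in that domain. This gives the first part of (H2). For (H5) and (H6), replace composite domains by their members. The remaining conditions (H3), (H4) and (H7) are unaffected.

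Now take basic domains $U\sqsubsetneq W$. Let $\mathcal O$ be the set of basic domains nested in $W$ and orthogonal to $U$. We check that its maximal elements are pairwise orthogonal.

- If $U$ is a region, $\mathcal O$ consists of twists $[u]$ with $u\supset U$.
- If $U=[v]$ and $v\cap W=\emptyset$, then $\mathcal O$ consists of twists $[u]$ with $M_u$ containing the wall $M_v\cap M_W$.
- If $U=[v]$ and $W'=v\cap W\neq\emptyset$, then $W'\in\mathcal O$. By the Helly property, every element of $\mathcal O$ is nested in $W'$ or is a twist $[u]$ with $u\supset W'$.

In each case the maximal elements form a domain whose basic subdomains are exactly $\mathcal O$. For composite domains, apply this to one member at a time. The resulting domain is orthogonal to the given subdomain, so it is proper. This proves (H1).

Finally, $\Gamma_H$ acts freely on the vertices of $X_H$, so there is an equivariant quasi-isometry $X_H\to M$. Pull back the hierarchy, first thickening the sets $\mathcal R_U$ uniformly. Both $\mathcal CT$ and $\hat X_H$ are obtained by coning off the proper regions, so we may use $\hat X_H$ as the maximal space. This proves Proposition 6.2. ∎

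## 7. Assembling the cusps

We prove (3)⇒(1) in Theorem A. Assume that $G$ is PGF and that no member of $\mathcal H$ has a triangle.

Translate the hierarchies of Proposition 6.2 to all the $X_P$. We call these the *local* hierarchies. Let $\mathfrak S_P$ be the set of non-maximal domains of $X_P$.

Define a retraction $r_P:X\to X_P$ as follows. Write $x=s_\tau(g)$, choose a $\hat G$-nearest point $h\in P$ to $g$, and put $r_P(x)=s_\tau(h)$. For $U\in\mathfrak S_P$, let $\pi'_U$ be $r_P$ followed by the local projection. Since $\Gamma$ acts freely on the vertices of $X$, these and later choices can be made equivariantly.

**Lemma 7.1.** *Let $U\in\mathfrak S_P$. Every edge of $X$, and every $Q$-edge with $Q\ne P$, has uniformly bounded image under $\pi'_U$.*

*Proof.* Consider a $Q$-edge from $s_\tau(g)$ to $s_{\tau'}(g')$, with support $B$. Let $h\in P$ be the initial vertex of a shortest path from $P$ to $Q$. By (R2) and (2.1), the retracted endpoints are boundedly close to the endpoints of
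$$\sigma=[s_\tau(h),s_{\tau'}(h)].$$
Lemma 2.2(3) gives $\iota(\sigma,B)\le4\nu$. By Lemma 3.1(b), any subsegment of $\sigma$ that does not cross some support of $P$ has bounded length.

Suppose two points of $\sigma$ are joined by a path of length $n$ in $\hat X_P$. Projecting this path to the dual tree shows that the segment between them is covered by at most $C(n+1)$ proper regions. So that segment has length at most $C(n+1)$. Thus $\sigma$, parametrized by arclength, is a uniform quasigeodesic of $\hat X_P$.

Only a bounded part of $\sigma$ can therefore lie near $\mathcal R_U$ in $\hat X_P$. That part has bounded projection to $\mathcal CU$ by the Lipschitz property. The two remaining parts have bounded projection by the local (H4).

Now consider an edge of $X$. If $P$ is the only cusp, then $X=X_P$ and there is nothing to prove. Otherwise, every $g$ is at bounded $d_G$-distance from a cusp $Q\ne P$. By (2.1), the two sections are boundedly close over a point of $Q$, and the same argument applies. ∎

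Call an edge of $\hat X$ *$U$-active* if its image under $\pi_U'$ has diameter greater than a large fixed constant. Lemma 7.1 and the local (H4) give:

**(7.1)** *For $U\in\mathfrak S_P$, every $U$-active edge is a $P$-edge at bounded $\hat X_P$-distance from $\mathcal R_U$.*

The sets $\mathcal R_U$ have bounded diameter in $\hat X$, and $\hat X$ is hyperbolic by Proposition 4.4. Fix a large integer $R$. For $x\in X$, choose a geodesic of $\hat X$ from a point of $\mathcal R_U$ to $x$. Let $x_U$ be its vertex at time $R$, or $x$ if the geodesic is shorter. Define
$$\pi_U(x)=\pi'_U(x_U).$$
These maps have three properties.

**(a)** *On any fixed $\hat X$-neighbourhood of $\mathcal R_U$, the maps $\pi_U$ and $\pi_U'$ are boundedly close.* Indeed, the geodesic from $x_U$ to $x$ has bounded length and no active edge.

**(b)** *If a geodesic $[x,y]$ of $\hat X$ is sufficiently far from $\mathcal R_U$, then $d_U(x,y)$ is bounded.* By hyperbolicity, the distance from $x_U$ to $y_U$ is bounded independently of $R$. For large $R$, a geodesic between them has no active edge.

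**(c)** *Given $x$ and a ball of fixed radius in $\hat X$, there is a point $x'$ at bounded distance from the ball such that $\pi_U(x)$ is boundedly close to $\pi'_U(x')$ whenever $\mathcal R_U$ meets the ball.* Take $x'$ far enough along a geodesic from the centre to $x$, or $x'=x$ if that geodesic is short. Then apply (a) and (b).

The domains of $X$ are the elements of $\bigsqcup_P\mathfrak S_P$, together with a greatest domain. The greatest domain has space $\hat X$, the identity as projection, and $\mathcal R=X$. Keep the local relations and sets $\mathcal R_U$, and declare domains from different cusps transverse.

Condition (H1) is inherited from the local hierarchies. The projections are coarsely Lipschitz by (a), (b) and Lemma 7.1. Coarse surjectivity and (H6) follow from (a) and the local (H6). We check the remaining axioms.

**(H2).** The case where $V$ is the greatest domain is clear. If $\mathcal R_U$ is far from $\mathcal R_V$ in $\hat X$, use (b). Otherwise, (a) lets us replace $\pi_V$ by $\pi'_V$. For domains from the same cusp, use the local (H2). For different cusps, with $U\in\mathfrak S_P$, any two points of $\mathcal R_U$ are joined by a bounded path in $\hat X_P$. This path has no $V$-active edge.

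**(H3).** Suppose $\mathcal R_U$ and $\mathcal R_V$ are far apart. A shortest path from $x$ to the nearer one stays far from the other, so (b) applies.

Otherwise, use (c) to replace $x$ by a point $x'$ at bounded distance from both sets, and work with the maps $\pi'$. If $U$ and $V$ come from the same cusp $P$, apply the local (H3) to $r_P(x')$.

Suppose instead that $U\in\mathfrak S_P$ and $V\in\mathfrak S_Q$ with $P\ne Q$. Follow a bounded path from $x'$ to $\mathcal R_U$. Stop at the first vertex $z$ lying in the neighbourhood given by (7.1) for either $U$ or $V$. No earlier edge is active for either domain.

By symmetry, assume that $z$ is boundedly close to $\mathcal R_U$ in $\hat X_P$. Continue to $\mathcal R_U$ inside $\hat X_P$. The whole path has bounded length and no $V$-active edge, so $d_V(x,\mathcal R_U)$ is bounded.

**(H4) and (H5).** For $W\in\mathfrak S_P$, all the sets $\mathcal R_U$ with $U\sqsubseteq W$ meet $\mathcal R_W$. So (c) reduces both axioms to their local versions.

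For the greatest domain, (H4) is (b). For (H5), use Remark 6.1. By (a) and (b), an edge with large $d_U$ is $U$-active. It is therefore a $P$-edge with $U\in\mathfrak S_P$, and the local (H5) applies.

**(H7).** Suppose that $x_j,y_j$ have uniformly bounded projection distances, while $d_X(x_j,y_j)\to\infty$. Their distance in $\hat X$ is bounded.

After passing to a subsequence, we can join $x_j$ to $y_j$ by a fixed number of *steps*. Each step is a path in $X$ or in some $\hat X_P$, of length bounded independently of $j$. Minimize the number of steps over all subsequences and all such decompositions.

On a subsequence, some step has endpoints whose distance in $X$ tends to infinity. It lies in $\hat X_{P_j}$ for some cusps $P_j$. By the local (H7), there are $U_j\in\mathfrak S_{P_j}$ such that its $\pi'_{U_j}$-displacement tends to infinity. By (7.1), this step is boundedly close to $\mathcal R_{U_j}$ in $\hat X_{P_j}$.

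By (a), the total $\pi'_{U_j}$-displacement from $x_j$ to $y_j$ is bounded. So, on a further subsequence, a second step has unbounded displacement. By (7.1), it too lies in $\hat X_{P_j}$, boundedly close to $\mathcal R_{U_j}$. These two steps and everything between them can be replaced by one step in $\hat X_{P_j}$. This contradicts minimality.

The structure is equivariant and has finitely many orbits of domains. So $\Gamma$ is an HHG with maximal space $\hat X$. ∎

## 8. Triangles obstruct hierarchical hyperbolicity

The implication (1)⇒(2) of Theorem A is trivial. It remains to prove (2)⇒(3).

### Abelian subgroups of an HHG

We use the following theorem of Durham–Hagen–Sisto [DHS, Section 6, and Theorem 3.1 of the correction]. Let $k$ be an infinite-order element of an HHG. Then $\langle k\rangle$ has unbounded projection to a nonempty finite set $\operatorname{Big}(k)$ of domains. A power of $k$ acts loxodromically on each of their spaces, and all other projections of $\langle k\rangle$ are uniformly bounded.

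For a finitely generated free abelian subgroup $K$, let $\mathcal U(K)$ be the set of domains to which $K$ has unbounded projection. For large $\theta$, put
$$\mathcal F(K)=\{x: d_U(x,K)\le\theta\text{ for every }U\}.$$
The next lemma collects standard consequences. See [AH] for a general flat torus theorem.

**Lemma 8.1.**

1. *$\mathcal U(K)$ is the union of the sets $\operatorname{Big}(k)$ over the generators of any finite-index subgroup of $K$.*
2. *$\mathcal F(K)$ is $K$-invariant and quasi-isometric to $\mathbb R^{\mathcal U(K)}$. Up to finite Hausdorff distance, it does not depend on large $\theta$.*
3. *$|\mathcal U(K)|\ge\operatorname{rank}K$, with equality if $\mathcal F(K)$ lies in a bounded neighbourhood of $K$.*
4. *If $f$ centralizes $K$, then $f\mathcal F(K)$ is at finite Hausdorff distance from $\mathcal F(K)$.*
5. *$\mathcal F(K)$ lies in a bounded neighbourhood of the centralizer of a finite-index subgroup of $K$.*

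*Proof.* Each set $\operatorname{Big}(k)$ is $K$-invariant, so (1) follows from the triangle inequality. The same argument uniformly bounds the projections of $K$ outside $\mathcal U(K)$.

A finite-index subgroup $K'$ fixes each $U\in\mathcal U(K)$. It centralizes a loxodromic isometry of $\mathcal CU$, so $\pi_U(K)$ is a quasi-line. These domains are pairwise orthogonal. Otherwise, some $\rho^U_V$ would be a bounded $K'$-invariant subset of one of their spaces.

Choose arbitrary points on these quasi-lines, and use $\pi_V(1)$ in every other coordinate. This tuple is consistent, because each non-orthogonal pair of coordinates is close to that of an element of $K$. The realization theorem and the distance formula [BHS2, Theorems 3.1 and 4.5] give (2). Comparing growth gives (3). Since $fK=Kf$ is at finite Hausdorff distance from $K$, (2) also gives (4).

Finally, fix $k\in K'$. It has bounded displacement on $K$. So $d_U(x,kx)$ is bounded over all $U$ and all $x\in\mathcal F(K)$. By (H7), the element $x^{-1}kx$ takes finitely many values. Applying this to generators of $K'$ places $\mathcal F(K)$ in finitely many right cosets of the centralizer of $K'$. This proves (5). ∎

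### The obstruction

Let $G$ be PGF, and let $H\in\mathcal H$. We use the tree $T$ and the spaces $\mathbb V_W$ from Section 6. Their definitions do not require the absence of triangles.

For a vertex $w$ of $T$, each $t\in H^0$ has a unique lift that is the identity on the region $w$, away from the twisting collars. These lifts form a subgroup $Z_w\cong H^0$ of $\Gamma$. It commutes with the nonabelian free group $\Pi_w=\operatorname{Stab}_\Pi(w)$. For $\gamma\in\Gamma_H$, we have $\gamma Z_w\gamma^{-1}=Z_{\gamma w}$.

The lifts of $t$ at $w$ and $w'$ agree exactly when $n_e(t)=0$ for every edge $e$ of $[w,w']$. Indeed, just beyond the first edge with $n_e(t)\neq0$, the lift at $w$ acts as a nontrivial deck translation along $e$. This translation moves every other edge at that vertex.

Consequently, for any subtree $W$, the group
$$Z_W=\bigcap_{w\in W}Z_w$$
projects isomorphically onto $H^0\cap\mathbb V_W$. It is already the intersection of finitely many of the $Z_w$.

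The centralizer in $\Gamma$ of a finite-index subgroup of $Z_w$ lies in $\Gamma_H$, by (R3). It fixes $w$, since $Z_w\cap Z_{w'}$ has smaller rank whenever $w'\ne w$. So this centralizer contains $\Pi_w\times Z_w$ with finite index.

Now suppose that a finite-index subgroup $\Gamma'\le\Gamma$ is an HHG. Replace all the subgroups above by their intersections with $\Gamma'$.

**Lemma 8.2.** *For every subtree $W$, we have $|\mathcal U(Z_W)|=\operatorname{rank}Z_W$.*

*Proof.* First take $W=\{w\}$. By Lemma 8.1(5) and invariance, $\mathcal F(Z_w)$ is at finite Hausdorff distance from $Y\times Z_w$, for some $Y\subset\Pi_w$. The inclusion of $\Pi_w\times Z_w$ in $\Gamma'$ is a coarse embedding. So $Y$ is coarsely connected in $\Pi_w$. By Lemma 8.1(4), each translate $fY$ with $f\in\Pi_w$ is at finite Hausdorff distance from $Y$.

Suppose $Y$ is unbounded. Its limit set is then nonempty, closed and invariant, so it is all of $\partial\Pi_w$. A coarsely connected subset of a Cayley tree with full limit set is coarsely dense. Thus $\Pi_w$ coarsely embeds in a Euclidean space, which contradicts its exponential growth.

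So $Y$ is bounded, and $\mathcal F(Z_w)$ lies in a bounded neighbourhood of $Z_w$.

For general $W$, the set $\mathcal F(Z_W)$ therefore lies in a bounded neighbourhood of each $Z_w$ with $w\in W$. An intersection of bounded neighbourhoods of finitely many subgroups lies in a bounded neighbourhood of their intersection. So $\mathcal F(Z_W)$ lies in a bounded neighbourhood of $Z_W$, and Lemma 8.1(3) applies. ∎

Suppose that $H$ has a triangle, given by a region $W$ and boundary edges $e_1,e_2,e_3$. Put
$$K=Z_W,\qquad K_i=Z_{W\cup e_i},\qquad d=\operatorname{rank}K.$$
Each $K_i$ has rank $d-1$. By Lemma 8.2, there are domains $U_i\in\mathcal U(K)$ with
$$\mathcal U(K_i)=\mathcal U(K)\setminus\{U_i\}.$$

For $i\ne j$, pairwise independence implies that $K_iK_j$ has finite index in $K$. By Lemma 8.1(1), the three domains $U_i$ are therefore distinct. Hence
$$|\mathcal U(K_1\cap K_2\cap K_3)|\le d-3 .$$
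But the three functionals are dependent, so $K_1\cap K_2\cap K_3$ has rank $d-2$. This contradicts Lemma 8.1(3), and completes the proof of Theorem A. ∎

### Proof of Corollary C

Section 7 proves the "if" direction. Conversely, suppose $\Gamma$ has an HHG structure with maximal space $\hat\Gamma$. Then $\hat\Gamma$ is hyperbolic, and the action on it is acylindrical [BHS1, Theorem 14.3].

Suppose (Fill) fails. Then two nontrivial multitwists from distinct cusps have supports that do not cross some curve. They have lifts commuting with an element $\gamma\in\Pi$ that represents this curve. By (R3), the group generated by these lifts contains an element $f$ that is loxodromic on $\hat G$, and hence on $\hat\Gamma$. But $\langle f,\gamma\rangle\cong\mathbb Z^2$, which contradicts acylindricity.

So (Fill) holds, and $G$ is PGF by Theorem B. Theorem A then excludes triangles. ∎
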